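\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}

\title{Witten's conjecture for Hodge integrals:\\ the complete list}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\E{{\mathbb E}}
\def\cD{{\cal D}}
\def\cG{{\cal G}}
\def\cK{{\cal K}}
\def\cO{{\cal O}}
\def\cP{{\cal P}}
\def\cV{{\cal V}}
\def\oL{{\overline L}}
\def\ocM{{\overline{{\cal M}}}}
\def\p{{\partial}}
\def\id{{\rm id}}
\def\ch{{\rm ch}}
\def\const{{\rm const}}
\def\qed{\hfill$\square$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\maketitle

\begin{abstract}
\noindent
By Witten's conjecture, the generating function for integrals of
$\psi$-classes satisfies the KdV equation. We find all multiplicative
characteristic classes of the Hodge bundle whose insertion into these
integrals yields a function that still satisfies some algebraic partial
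differential equation. They form two two-parameter families and 52
one-parameter families. The first family is the known one, governed by the
KP hierarchy. The second consists of quintuple Hodge classes and is governed
by the BKP hierarchy. The others correspond to the sporadic integral ratios
of factorials.
\end{abstract}

\section{Introduction}

The moduli space $\ocM_{g;n}$ of stable curves carries the classes
$\psi_1,\dots,\psi_n$ of the cotangent lines at the marked points and the
Chern classes $\lambda_j$ of the Hodge bundle~$\E$. By a {\it Hodge class}
we mean a multiplicative characteristic class of~$\E$. It has the form
$$
\Omega=\exp\sum_{k\ge1}q_k\,\ch_{2k-1}(\E),\qquad q_k\in\C .
$$
For example, $q_k=(2k-2)!\,a^{2k-1}$ gives
$\Lambda(a)=1+a\lambda_1+a^2\lambda_2+\dots$.
Put $t(\psi)=t_0+t_1\psi+t_2\psi^2+\dots$ and form the generating function
$$
F=F_\Omega=\sum_{2g-2+n>0}\frac{\hbar^{2g-2+n}}{n!}
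\int_{\ocM_{g;n}}\Omega\;t(\psi_1)\dots t(\psi_n)
\ \in\ \C[t_0,t_1,\dots][[\hbar]].
$$

For $\Omega=1$, Witten's conjecture~\cite{W}, first proved by
Kontsevich~\cite{K}, says that $U=\p^2F/\p t_0^2$ solves the KdV equation
\begin{equation}\label{KdV}
\frac{\p U}{\p t_1}=U\frac{\p U}{\p t_0}+\frac1{12}\frac{\p^3U}{\p t_0^3}.
\end{equation}
Kazarian and Lando~\cite{KL} obtained~(\ref{KdV}) as the leading term of a
differential equation for linear Hodge integrals, which comes from Hurwitz
numbers. Kazarian~\cite{Ka} then showed that $F_{\Lambda(a)}$ solves the whole
KP hierarchy after a linear change of variables. Alexandrov~\cite{A} and
Kramer~\cite{Kr} extended this to the triple Hodge classes satisfying the
Calabi--Yau condition; see also~\cite{Z}. The same triple classes are singled
out by the Heisenberg--Virasoro symmetries of KP~\cite{A} and by the
constancy of a Poisson bracket~\cite{BCMS}. Spin Hurwitz numbers relate the
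class $\Lambda(2)\Lambda(-1)$ to the BKP hierarchy~\cite{GKL,AS,GKLS}. For a
general~$\Omega$ there is still an integrable hierarchy~\cite{BPS,DLYZ}, but
its equations are given by infinite series in the derivatives.

We determine for which~$\Omega$ there is an equation of finite order, of
any kind. Call a power series $\phi=\sum c_d\psi^d$ an {\it insertion}, and
set $\p_\phi=\sum c_d\,\p/\p t_d$. We say that $F$ is {\it differentially
algebraic} if, for some linearly independent insertions
$\phi_1,\dots,\phi_r$, the derivatives
$\p_{\phi_1}^{k_1}\dots\p_{\phi_r}^{k_r}F$ satisfy a nontrivial polynomial
relation with coefficients in $\C((\hbar))[t_0,t_1,\dots]$. Thus linear
changes of variables are allowed, and neither the order nor the degree of the
equation is restricted.

The answer involves {\it integral factorial ratios}. These are collections of
positive integers $(m_1,\dots,m_k;l_1,\dots,l_{k+1})$, with $m_i\ne l_j$ and
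$\sum m_i=\sum l_j$, such that
\begin{equation}\label{ratio}
\frac{(m_1n)!\dots(m_kn)!}{(l_1n)!\dots(l_{k+1}n)!}\in\Z
\qquad\mbox{for all }n\ge0.
\end{equation}
Bober~\cite{Bo}, confirming a conjecture of Vasyunin, proved that up to a
common factor such a collection has one of the forms
\begin{equation}\label{series}
(i+j;\,i,j),\qquad(2i,2j;\,i,j,i+j),\qquad(2i,j;\,i,2j,i-j),
\end{equation}
or is one of 52 {\it sporadic} collections tabulated in~\cite{Bo}.

\begin{theorem}\label{main}
The function $F_\Omega$ is differentially algebraic if and only if $\Omega$ is
one of the following classes:
\begin{itemize}
\item[\rm(A)] $\Lambda(a)\Lambda(b)\Lambda(c)$, where $ab+bc+ca=0$;
\item[\rm(B)] $\Lambda(a/2)\Lambda(-a)\Lambda(b/2)\Lambda(-b)\Lambda(c)$,
where $ab+bc+ca=0$;
\item[\rm(C)] $\prod_i\Lambda(u/m_i)\prod_j\Lambda(-u/l_j)$, where $u\ne0$ and
$(m;l)$ is one of the $52$ sporadic integral factorial ratios.
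\end{itemize}
Here $a,b,c,u$ are complex numbers. In each case $e^F$ satisfies a nontrivial
Hirota bilinear equation of finite order.
\end{theorem}

For instance, Chebyshev's ratio $(30,1;15,10,6)$ gives the class
$$
\Lambda(1)\Lambda(30)\Lambda(-2)\Lambda(-3)\Lambda(-5).
$$
Family~(A) is the one of~\cite{Ka,A,Kr}. For family~(B), which contains the
spin Hurwitz class as the case $b=c=0$, the equations are as follows.

\begin{theorem}\label{BKP}
Let $\Omega$ be a class~{\rm(B)} with $a+b\ne0$. For odd $k>0$ set
$$
\phi_k=\sqrt{-a-b}\;
\frac{(2-a\psi)(2-3a\psi)\dots(2-(k-2)a\psi)}
{(2+b\psi)(2+3b\psi)\dots(2+kb\psi)}.
$$
The substitution $t(\psi)=p_1\phi_1+p_3\phi_3+\dots$ turns $e^F$ into a
$\tau$-function of the BKP hierarchy with the times $p_k/k$. In particular,
with subscripts denoting derivatives in the~$p_k$,
\begin{equation}\label{BKP1}
F_{111111}+30F_{11}F_{1111}+60F_{11}^3
=15F_{1113}+90F_{11}F_{13}+45F_{33}-45F_{15}.
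\end{equation}
\end{theorem}

If no change of variables is allowed, as in~(\ref{KdV}), the list is much
shorter.

\begin{theorem}\label{orig}
The function $F_\Omega$ satisfies a nontrivial algebraic differential
equation in finitely many of the variables~$t_d$ if and only if
$\Omega=\Lambda(a)$ or $\Omega=\Lambda(a/2)\Lambda(-a)$ for some $a\in\C$.
\end{theorem}

Besides the Witten--Kontsevich theorem, the proof relies on
\begin{itemize}
\item Mumford's formula for $\ch(\E)$~\cite{M}, in the operator form
of~\cite{FP,G1};
\item the soliton solutions of the KdV, KP and BKP
hierarchies~\cite{DJKM,JM};
\item the relation between factorial ratios and algebraic hypergeometric
functions~\cite{BH,RV,Bo}.
\end{itemize}
We first show that $F$ satisfies the same equations as a family of
multisoliton functions. Their interaction factor is the phase factor that
appears in Givental's conjugation of vertex operators~\cite{G2}. An equation
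can exist only if this factor is algebraic in a suitable sense, and the main
part of the work is to find all~$\Omega$ for which it is. We then construct
the equations. In case~(C) they are modelled on those of Kac and
Wakimoto~\cite{KW} and of Givental and Milanov~\cite{GM}.
Theorems~\ref{main} and~\ref{BKP} are proved in Sec.~2. In Sec.~3 we prove
Theorem~\ref{orig} and extend Theorem~\ref{main} to differential-difference
equations and to $\kappa$-classes.

\section{Proof}

\subsection{Hodge integrals and solitons}

Attach to $\Omega$ the series
$$
R(\psi)=\exp\Bigl(-\sum_{k\ge1}\frac{B_{2k}}{(2k)!}q_k\psi^{2k-1}\Bigr),\qquad
\sum_{i,j\ge0}V_{ij}\psi^i\psi'^j=\frac{1-R(\psi)R(\psi')}{\psi+\psi'},
$$
where the $B_{2k}$ are the Bernoulli numbers. The series $R$
determines~$\Omega$, and products of classes correspond to products of series.
For $\Lambda(a)$ we have $R=S(-1/(a\psi))$, where $S(\xi)=1/S(-\xi)$ is
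Stirling's series, $\Gamma(\xi)\sim\sqrt{2\pi/\xi}\,(\xi/e)^\xi S(\xi)$.

Write $\p_d=\p/\p t_d$ and $V(\p)=\sum V_{ij}\p_i\p_j$. Mumford's formula
states~\cite{M,FP,G1} that $Z=e^F$ is given by
\begin{equation}\label{Giv}
Z(t)=\bigl(e^{V(\p)/2}Z^\circ\bigr)(Rt).
\end{equation}
Here $Rt$ is the product $R(\psi)t(\psi)$, and $F^\circ=\log Z^\circ$ is
obtained from the function $F$ for $\Omega=1$ by adding
$\hbar^{-1}\psi(1-R(\psi))$ to $t(\psi)$. This shift affects only
$t_2,t_3,\dots$ and amounts to inserting $\kappa$-classes.

By the Witten--Kontsevich theorem, $Z^\circ$ is a $\tau$-function of the KdV
hierarchy. We use this in the following form. Give $\p_d$ the weight $2d+1$.
Then every derivative of $F^\circ$ of order at least two is a polynomial, of
the same weight, in the functions $u_k=\p_0^{k+2}F^\circ$. These polynomials
are the same for all $\tau$-functions of the hierarchy.

Introduce a variable $\zeta$ and put
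$$
x=\frac{\zeta^2}2,\qquad D=\frac d{dx},\qquad \sigma:\zeta\mapsto-\zeta,\qquad
e_d=\frac{2\zeta^{2d+1}}{(2d+1)!!}\quad(d\ge-1),
$$
so that $e_{-1}=2/\zeta$ and $De_d=e_{d-1}$. For
$\phi\in\psi^{-1}\C[[\psi]]$ let $\omega_\phi(\zeta)$ be the result of replacing
each $\psi^d$ by $e_d$ in the product $R\phi$. The map
$\phi\mapsto\omega_\phi$ is a bijection between insertions and odd power
series in~$\zeta$, and $D\omega_\phi=\omega_{\phi/\psi}$. The odd Laurent series
$$
K=\omega_{1/\psi}=2/\zeta+\dots
$$
determines $\Omega$, since termwise integration gives
\begin{equation}\label{Lap}
\int_0^\infty e^{-x/\psi}K\,dx=\sqrt{2\pi\psi}\,R(\psi).
\end{equation}

Define the {\it interaction factor} and the {\it $N$-soliton function} by
\begin{gather*}
A(\zeta_1,\zeta_2)=\Bigl(\frac{\zeta_1-\zeta_2}{\zeta_1+\zeta_2}\Bigr)^2
\exp\sum_{i,j}V_{ij}e_i(\zeta_1)e_j(\zeta_2),\\
\tau_N=\sum_{I\subset\{1,\dots,N\}}\ \prod_{i,j\in I,\ i<j}A(\zeta_i,\zeta_j)
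\prod_{i\in I}y_i,\qquad\mbox{where}\quad
\p_\phi y_i=\omega_\phi(\zeta_i)\,y_i .
\end{gather*}
For $R=1$ this is the usual $N$-soliton $\tau$-function $\tau_N^\circ$ of the
KdV hierarchy.

Let $D_i,\sigma_i$ act on the variable~$\zeta_i$, and put $\delta=D_1+D_2$.
Then
\begin{equation}\label{A}
\delta\log A=-K(\zeta_1)K(\zeta_2),\qquad \sigma_2A=A^{-1},\qquad
A|_{\zeta_2=0}=1.
\end{equation}
Indeed, the first factor of $A$ contributes $-e_{-1}(\zeta_1)e_{-1}(\zeta_2)$,
and on the exponent $\delta$ acts as multiplication by $1/\psi+1/\psi'$.

Write $K^{(j)}=D^jK$ and $K^{(-j-1)}=\omega_{\psi^j}$ for $j\ge0$. For any
series $G$ in the first variable, the equation
$\delta W=G(\zeta_1)K(\zeta_2)$ has exactly one solution that is an odd power
series in~$\zeta_2$, namely
\begin{equation}\label{W}
W=\sum_{j\ge0}(-1)^j(D^jG)(\zeta_1)\,K^{(-j-1)}(\zeta_2).
\end{equation}
Hence the properties~(\ref{A}) characterize~$A$. Moreover, the coefficients
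of $A$ as a series in $\zeta_2$ generate the field
$$
L=\C(K,DK,D^2K,\dots)\subset\C((\zeta)).
$$

Call an equation $P[F]=0$ {\it autonomous} if $P$ is a polynomial with complex
coefficients in derivatives $\p_{\phi_1}^{k_1}\dots\p_{\phi_r}^{k_r}F$ of order
at least two.

\begin{lemma}\label{sol}
{\rm1.} An autonomous equation holds for $F$ if and only if it holds for
$\log\tau_N$ for all~$N$.

{\rm2.} If $F$ is differentially algebraic, then it satisfies a nontrivial
autonomous equation with the same insertions.
\end{lemma}

{\bf Proof.} For large $m$ we have $Z^mP[F]=Q\,Z^{\otimes m}|_{\rm diag}$,
where $Q$ is a symmetric polynomial in $m$ copies $\p^{(1)},\dots,\p^{(m)}$ of
the derivatives. Adding a linear function to $F$ does not change $P[F]$, so
$Q$ depends only on the differences $\p^{(i)}-\p^{(j)}$. Any homogeneous
polynomial in these differences, applied to $(Z^\circ)^{\otimes m}$, gives on
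the diagonal $(Z^\circ)^m$ times a polynomial of the same weight in the~$u_k$.
Therefore~(\ref{Giv}) and the identity
$$
\sum_iV(\p^{(i)})=\frac1mV\Bigl(\sum_i\p^{(i)}\Bigr)
+\frac1m\sum_{i<j}V(\p^{(i)}-\p^{(j)})
$$
give
$$
Z^mP[F]=\Bigl(e^{V(\p)/(2m)}
\bigl((Z^\circ)^m\widetilde P(u_0,u_1,\dots)\bigr)\Bigr)(Rt).
$$
Here $\widetilde P$ is a power series with finitely many terms of each weight,
depending linearly on~$P$. The same computation, with the same
$\widetilde P$, applies to $\tau_N^\circ$ in place of $Z^\circ$. In that case
the weight is the degree in the $\zeta_i$, and $Z$ is replaced by $\tau_N$ with
rescaled~$y_i$. The operator $e^{V(\p)/(2m)}$ is invertible. It thus suffices
to show that a nonzero $\widetilde P$ vanishes neither on all the
$\tau_N^\circ$ nor on~$Z^\circ$.

For $\tau_N^\circ$ we have $u_k=\sum_i(2\zeta_i)^{k+2}y_i+O(y^2)$, so
$u_0,\dots,u_{N-1}$ are algebraically independent. Since components of
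different weights vanish separately, this settles the case of solitons.

For $Z^\circ$ pass to the variables $T_d=\hbar t_d$. Then
$u_k=\hbar^k(v^{(k)}+O(\hbar^2))$, where $v^{(k)}=\p^kv/\p T_0^k$ and the genus
zero part $v$ solves
$$
v=T_0+T_1v+\sum_{d\ge2}(T_d+\const_d)\,v^d/d!.
$$
The lowest term of $\widetilde P$ in $\hbar$ is given by a nonzero element of
$\C[v',v'',\dots][[v]]$. Divide it by the largest possible power of $v$ and
set $T_0=0$, so that $v=0$. We get a nonzero polynomial in the
$v^{(k)}|_{T_0=0}$. These are algebraically independent, because the $k$th of
them depends on $T_k$ and not on $T_{k+1},T_{k+2},\dots$. The first statement
follows.

The last argument also works if $\widetilde P$ is a Laurent series
in~$\hbar$. So if $\sum\hbar^jP_j[F]=0$, with autonomous $P_j$ from a
finite-dimensional space, then each $P_j[F]=0$. Now let $F$ be differentially
algebraic. Its equation has coefficients in a finitely generated differential
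field $\C((\hbar))(t_0,\dots,t_d)$. By Kolchin's theorem on the dimension
polynomial~\cite[Ch.~II]{Ko}, the derivatives of order at most $s$ then have
transcendence degree $O(s^{r-1})$ over this field, and hence over
$\C((\hbar))$. The number of derivatives of orders $2,\dots,s$ grows as
$s^r/r!$. So they are dependent over $\C((\hbar))$, which proves the second
statement.\qed

\subsection{Algebraicity of the interaction factor}\label{s:alg}

Let $\cK_N$ be the subfield of the fraction field of
$\C[[\zeta_1,\dots,\zeta_N]]$ generated by the fields
$\C((\zeta_1)),\dots,\C((\zeta_N))$.

\begin{theorem}\label{alg}
If $F$ is differentially algebraic, then $A$ is algebraic over~$\cK_2$.
\end{theorem}

{\bf Proof.} Suppose $A$ is transcendental. Then the elements
$A_{ij}=A(\zeta_i,\zeta_j)$, $i<j$, are algebraically independent
over~$\cK_N$. Indeed, otherwise one of them, say $A_{12}$, is algebraic over
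the field generated by $\cK_N$ and the others. After clearing denominators,
the coefficients of its equation are finite sums of products of a power
series not containing $\zeta_1$ and one not containing~$\zeta_2$. The
coefficient of a suitable monomial in $\zeta_3,\dots,\zeta_N$ is then a
nontrivial equation for $A_{12}$ over~$\cK_2$.

Consequently, an autonomous equation $P$ for $F$ holds for $\log\tau_N$ with
the $A_{ij}$ replaced by arbitrary numbers. Let $P$ involve $r$ linearly
independent insertions and $m$ derivatives $\p^{\bf k}$, ${\bf k}\in\Z_{\ge0}^r$.
Take $N=rm$ and divide the indices into $m$ groups of size~$r$. Set
$A_{ij}=\varepsilon^{-2}$ inside a group and $A_{ij}=1$ otherwise, and multiply
each $y_i$ by $\varepsilon^{r-1}$. A $j$-element subset of a group acquires the
factor $\varepsilon^{j(r-j)}$. Letting $\varepsilon\to0$, we see that $P$
vanishes on
$$
\sum_{s=1}^m\log(1+Y_s),\qquad
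\p_{\phi_j}Y_s=\eta_{s,j}Y_s,\qquad
\eta_{s,j}=\sum_i\omega_{\phi_j}(\zeta_i),
$$
where $Y_s=\prod_iy_i$ and $i$ runs over the $s$th group.

For fixed $s$ the Jacobian
$\det(\p\omega_{\phi_j}(\zeta_i)/\p\zeta_i)$ is nonzero, so the monomials
$\eta_s^{\bf k}$ are linearly independent over~$\C$. Different groups involve
different variables, so the square matrix $(\eta_s^{\bf k})$ is nondegenerate.
The homogeneous part of $P$ of lowest degree vanishes at the point with the
coordinates $\sum_s\eta_s^{\bf k}Y_s$, identically in~$Y$. Hence $P=0$,
contrary to Lemma~\ref{sol}.\qed

From now until the end of Sec.~\ref{s:one} we assume that $A$ is algebraic
over $\cK_2$, say of degree~$d$. Let $A'\in\cK_2$ be its norm. The ratio
$A'/\sigma_2A'$ is inverted by $\sigma_2$, and its logarithmic
$\delta$-derivative is $-2d\,K(\zeta_1)K(\zeta_2)$. By the uniqueness
in~(\ref{W}) it equals $\pm A^{2d}$. Thus
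$$
B=A^h\in\cK_2,\qquad h=2d.
$$

Write $B=\sum f_i(\zeta_1)b_i(\zeta_2)\big/\sum g_i(\zeta_1)b_i(\zeta_2)$ with
linearly independent~$b_i$. Expansion in $\zeta_2$ turns this into a system of
linear equations for the $f_i,g_i$ with coefficients in~$L$. So we may take
$f_i,g_i\in L$, and then they generate~$L$. Repeating the argument in the
other variable, we conclude that

{\it the field $L$ is finitely generated, and $B$ belongs to the fraction
field of $L\otimes L$.}

Tensor products are taken over~$\C$. Let $n$ denote the transcendence degree
of~$L$. We regard $B$ as a symmetric rational function on the square of a
variety with function field~$L$, and $D$ as a rational vector field on this
variety. Let $I\subset L\otimes L$ be the radical ideal of the zeros and poles
of~$B$. Since $\delta B/B=-hK\otimes K$ lies in $L\otimes L$, we have
$\delta I\subset I$.

\subsection{Branches and their singularities}

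For an algebraically closed field $k\supset\C$, let $\cP_k$ be the field of
Puiseux series in $x$ over~$k$, and let $\cP=\cP_\C$. Extend $\sigma$ to $\cP_k$
by $x^\rho\mapsto e^{2\pi i\rho}x^\rho$. Let $\oL\subset\cP$ be the algebraic
closure of~$L$. A {\it branch} is an embedding $\iota:L\to\cP_k$ over~$\C$ that
commutes with~$D$. The inclusion $\id:L\to\cP$ is an example.

Two branches take values in $k((s))$, where $s^e=x$ for some even~$e$. By the
Wronskian criterion their images are linearly disjoint from~$k$ over~$\C$. So
we can substitute them into~$B$, using independent variables $s_1,s_2$, and
obtain a ratio $B(\iota_1,\iota_2)$ of nonzero elements of $k[[s_1,s_2]]$.
Denote by $\langle\iota_1,\iota_2\rangle$ its order along $s_1=s_2$, divided
by~$h$. If this number is not zero, then the homomorphism
$\iota_1\cdot\iota_2:L\otimes L\to\cP_k$ annihilates~$I$.

\begin{lemma}\label{loc}
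For each branch $\iota$ there is a rational number $c_\iota$ such that
$$
\iota K-c_\iota K\in k[[x]],\qquad
B(\iota,\id)=\Bigl(\frac{\zeta_1-\zeta_2}{\zeta_1+\zeta_2}\Bigr)^{2hc_\iota}
\cdot\mbox{\rm unit}.
$$
For any two branches,
$\langle\iota_1,\iota_2\rangle-\langle\iota_1,\sigma\iota_2\rangle
=4c_{\iota_1}c_{\iota_2}$.
\end{lemma}

{\bf Proof.} The function $\delta\log B(\iota_1,\iota_2)$ has poles only on the
axes. So any other component of the divisor of $B(\iota_1,\iota_2)$ is tangent
to $\delta$, and $x_1=x_2$ on it. Thus $B(\iota_1,\iota_2)$ is a unit times
$$
H=s_1^{i}s_2^{j}\prod_{\epsilon^e=1}(s_1-\epsilon s_2)^{m_\epsilon}.
$$
The function $B(\iota,\id)$ is inverted by~$\sigma_2$. So in this case
$i=j=0$ and the $m_\epsilon$ alternate in sign, which gives the second formula
and defines~$c_\iota$. Then $W=c_\iota\log A-h^{-1}\log B(\iota,\id)$ is, up to a
constant, a power series in $s_1,s_2$ that is odd in~$\zeta_2$. It is given
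by~(\ref{W}) with $G=\iota K-c_\iota K$. Hence all the $D^jG$ are power series
in~$s$, that is, $G\in k[[x]]$.

For two branches it follows, again by formulas of the form~(\ref{W}), that
$\iota_1K\otimes\iota_2K-c_{\iota_1}c_{\iota_2}K\otimes K$ is $\delta$ of a power
series. Such a derivative has no terms of total degree $-1$ in $x_1,x_2$.
Comparing the terms of this degree, we see that $\delta$ annihilates
$$
\log H-2hc_{\iota_1}c_{\iota_2}\log\frac{\zeta_1-\zeta_2}{\zeta_1+\zeta_2}.
$$
By homogeneity this is a multiple of $\log(x_1-x_2)$ plus a constant. The last
formula follows.\qed

Call a prime divisor on a normal variety with function field $L$, or with a
larger differential function field, {\it logarithmic} if $D$ preserves its
local ring and the maximal ideal of this ring. Along such a divisor in the
first factor, $\delta B/B$ has no pole. Hence

{\it the function $K$ and all its derivatives are regular along logarithmic
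divisors.}

\subsection{Reduction to a curve}

A {\it curve field} is an algebraically closed $D$-stable subfield of $\oL$ of
transcendence degree one over~$\C$. We are going to show that $\oL$ is
generated by at most two of them, up to algebraic closure.

A {\it component} is a minimal prime ideal $\Sigma$ over $I$ in
$L\otimes\oL$. If $X$ is a normal projective model of~$L$, then $\Sigma$ is a
hypersurface in $X_{\oL}$ that is not defined over~$\C$. Let
$E_\Sigma\subset\oL$ be the algebraic closure of its field of definition.

\begin{lemma}\label{gen}
An algebraically closed subfield $L_1\subset\oL$ that contains $\C$ and all
the $E_\Sigma$ coincides with~$\oL$.
\end{lemma}

{\bf Proof.} The divisor of $B$ on $X_{\oL}$ is defined over~$L_1$. So $B$ is
defined over $L_1$ up to a factor from~$\oL$. Expand $B$ in~$\zeta_1$. The
constant term is~$1$, so all the coefficients lie in~$L_1$. They
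generate~$L$.\qed

Call a branch {\it large} if $c_\iota\ne0$ and $\iota L$ contains $n-1$ power
series whose constant terms are algebraically independent over~$\C$.

\begin{lemma}\label{large}
For each component $\Sigma$ there is a large branch $\iota$ such that
$\iota\cdot\id:L\otimes\oL\to\cP_k$ annihilates~$\Sigma$.
\end{lemma}

{\bf Proof.} The point is to choose a suitable model~$X$. Fix a transcendence
basis $y=(y_1,\dots,y_n)$ of~$L$. The ideal $I\cap(L\otimes\C(y))$ is generated
by a polynomial $P\in L[y]$. By Lemma~\ref{gen} and the symmetry of~$B$, the
field $L$ is finite over the field generated by the ratios of the coefficients
of~$P$. Take these coefficients as homogeneous coordinates of a projective
variety, and let $X$ be its normalization in~$L$.

We claim that every prime divisor $\cD\subset X$ is either logarithmic or
transversal to the trajectories of~$D$. Let $\cO$ be its local ring and $s$ a
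uniformizer. Suppose $\cD$ is not logarithmic, and take the least $j\ge1$ for
which $s^jD$ preserves $\cO$ and~$s\cO$. It induces a derivation $\theta$ of
$\C(\cD)$. Scale $P$ so that its coefficients lie in $\cO$ and one of them
is~$1$, and let $\bar P\in\C(\cD)[y]$ be its reduction.

The derivation $s^j\delta$ of $\cO\otimes L$ preserves the ideals
$I'=I\cap(\cO\otimes L)$ and $(s)$, and hence the radical of their sum. The
ring $(\cO\otimes L)/I'$ is an integral extension of $(\cO\otimes\C(y))/(P)$.
So this radical intersects $\cO\otimes\C(y)$ in the radical of $(P,s)$.
Modulo~$s$ our derivation is $\theta\otimes1$. Thus $\theta\otimes1$ preserves
the radical of $(\bar P)$ in $\C(\cD)\otimes\C(y)$. Let $\pi\in\C(\cD)[y]$ be an
irreducible factor of $\bar P$ with one coefficient equal to~$1$. Either $\pi$
has complex coefficients or it divides $\theta\pi$, and in both cases
$\theta\pi=0$. Hence $\theta$ annihilates the coefficients of~$\bar P$. By the
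construction of~$X$, the field $\C(\cD)$ is algebraic over them, so $\theta=0$.

It follows that $s^{j-1}D$ preserves~$\cO$. By the minimality of~$j$ it takes
$s$ to a unit, which proves the claim. Taylor expansion along this vector
field identifies the completion of $\cO$ with $\C(\cD)[[v]]$ in such a way that
$s^{j-1}D=d/dv$. Putting $x=\int_0^vs^{j-1}dv$, we get a branch
$\iota_\cD$. It maps $\cO$ to power series whose constant terms fill~$\C(\cD)$.

The hypersurface $\Sigma$ is defined over a field $\C((s_2))$, $s_2^e=x_2$.
Since $X$ is projective, the limit of $\Sigma$ at $s_2=0$ is a nonempty
hypersurface in~$X$. Let $\cD$ be one of its components. Then $B$ is not a unit
at the generic point of $\cD\times\{0\}$ in $X\times{\rm Spec}\,\C[[s_2]]$. If
$\cD$ were logarithmic, (\ref{W}) would give $B\in1+\zeta_2\cO[[\zeta_2]]$,
which is a unit. So $\iota_\cD$ is defined. By Lemma~\ref{loc},
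$c_{\iota_\cD}\ne0$, and the closure of $\Sigma$ contains one of the formal
curves $s_1=\epsilon s_2$. Composing $\iota_\cD$ with a power of~$\sigma$, we
make $\epsilon=1$.\qed

\begin{lemma}\label{curve}
Each $E_\Sigma$ is a curve field. It equals $\iota'\oL\cap\cP$ for some large
branch~$\iota'$, extended to~$\oL$.
\end{lemma}

{\bf Proof.} Take $\iota$ from Lemma~\ref{large}. Let $\iota'$ be a copy of it
over a copy $k'$ of~$k$, with $k$ and $k'$ algebraically independent
over~$\C$. By Lemma~\ref{loc}, after replacing $\iota'$ by $\sigma\iota'$ if
necessary, we have $\langle\iota,\iota'\rangle\ne0$. So the point $\iota$
of~$X$ lies on two hypersurfaces defined over $\cP_{k'}$: on $\Sigma$ and on the
one given by $(1\otimes\iota')I$. This point has transcendence degree at least
$n-1$ over $\cP_{k'}$, so it is generic in~$\Sigma$. Hence $\Sigma$ is a
component of the second hypersurface, and
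$E_\Sigma\subset\iota'\oL\cap\cP$. The latter field is $D$-stable. It has
transcendence degree at most one, since $\iota'$ is large. It remains to
recall that $E_\Sigma\ne\C$.\qed

If $f$ is a nonconstant element of a curve field, then $\C(f,Df)$ is the
function field of a compact curve on which $D$ is a meromorphic vector field.
We denote the dual meromorphic $1$-form by~$dx$. Its poles are the logarithmic
points.

\begin{theorem}\label{two}
Either $n=1$, or $n=2$ and $K=f-\sigma f$, where $f\in\C((\zeta))$ belongs to a
curve field and $f,\sigma f$ are algebraically independent.
\end{theorem}

{\bf Proof.} Let $n\ge2$. Fix a large branch $\iota$ for which
$E=\iota\oL\cap\cP$ is a curve field, and let $E^*=\iota^{-1}E$. Let $z$ be a
nonconstant element of a curve field other than~$E^*$. The branch $\iota$
defines a formal arc on the curve with function field $\C(z,Dz)$. If the
centre of this arc were a $\C$-point, integration of $dx$ would give
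$\iota z\in\cP$, that is, $z\in E^*$. So the centre is a transcendental point.
The form $dx$ is regular and nonzero there, whence $\iota z\in k[[x]]$ and
$\sigma\iota z=\iota z$.

Let $L'$ be the algebraic closure of the compositum of all curve fields other
than~$E^*$. We have shown that $\sigma\iota L'=\iota L'$. By Lemma~\ref{loc},
\begin{equation}\label{var}
\iota K-\sigma\iota K=2c_\iota K .
\end{equation}
If $L'=\oL$, this gives $K\in\iota\oL\cap\cP=E$ and $n=1$. So $L'\ne\oL$. By
Lemmas~\ref{gen} and~\ref{curve}, $\oL$ is algebraic over $E^*L'$. Thus $L'$ has
a transcendence basis $z_2,\dots,z_n$, which we take from the curve fields.
The elements $v_j=\iota z_j$ are fixed by~$\sigma$. They are algebraically
independent over~$\cP$, since $\iota$ is large. The two terms on the left
of~(\ref{var}) are algebraic over $E(v_2,\dots,v_n)$ and
$(\sigma E)(v_2,\dots,v_n)$, respectively. Specializing the $v_j$ to general
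complex numbers, we obtain
$$
K=f+g,\qquad f\in E,\quad g\in\sigma E .
$$

Hence $n=2$, $E\ne\sigma E$, and $f,g$ are not constant. Now $L'$ has
transcendence degree one, so there are exactly two curve fields, and
$\sigma^2E=E$. Since $\sigma K=-K$, the element $\sigma f+g=-(f+\sigma g)$ lies
in $E\cap\sigma E=\C$. It equals the constant term of~$K$, which is zero. So
$g=-\sigma f$ and $\sigma^2f=f$.\qed

\subsection{Transcendence degree two}\label{s:two}

Let $n=2$, and let $C$ be the curve with function field $\C(f,Df)$. Then
$L\subset\C(C\times C)$, and $B$ is a rational function of
$(p_1,\bar p_1,p_2,\bar p_2)\in C^4$. If $p$ is a pole of $dx$, then the divisor
$\{p\}\times C$ is logarithmic, so $f$ is regular at~$p$.

At any other point $p\in C$, put $x=\int_pdx$. Expanding at $p$ in the first
factor of $C\times C$, and at a transcendental point in the second, we get a
branch. Lemma~\ref{loc} shows that $f-c_pK$ is a power series in~$x$ near~$p$,
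for some $c_p\in\Q$. Since $f$ and $Df$ generate $\C(C)$, there are two
possibilities. Either $c_p=0$ and $dx\ne0$ at~$p$, or $c_p\ne0$, the form $dx$
has a simple zero at~$p$, and $f$ has a simple pole. In the second case
$\zeta$ is a local coordinate at~$p$, defined up to sign. The original series
$f$ is the expansion at one such point~$p_0$, and $c_{p_0}=1/2$.

For an irreducible curve $\Gamma\subset C\times C$, let $m(\Gamma)$ be the order
of $B$ along $\{(p_1,p_2)\in\Gamma\}$, divided by~$h$. For a formal curve that
is not algebraic put $m=0$. Apply Lemma~\ref{loc} to the branches at two zeros
$p,q$ of~$dx$, with independent transcendental points. It says that the two
formal curves through $(p,q)$ satisfy
$$
m(\zeta_1=\zeta_2)-m(\zeta_1=-\zeta_2)=4c_pc_q .
$$
So at least one of them is algebraic. The involution $\zeta\mapsto-\zeta$ is not
algebraic at~$p_0$, by Theorem~\ref{two}. Hence it is not algebraic at any
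zero, and exactly one of the two curves is algebraic. Choose the signs of the
local coordinates so that it is always $\zeta_1=\zeta_2$. Its multiplicity is
$4c_pc_q$. For $p=q$ this curve is the diagonal, so $4c_p^2=4c_{p_0}^2=1$.

Let $\Gamma$ be this algebraic curve through $(p_0,p)$, and let
$\epsilon=m(\Gamma)=\pm1$. The two pull-backs of $dx$ to $\Gamma$ coincide, so
$\Gamma$ matches poles of $dx$ with poles. It cannot match a zero with an
ordinary point, since the involution at that zero would then be algebraic. If
it matches two zeros $q,q'$, then $4c_qc_{q'}=\epsilon$, that is,
$c_{q'}=\epsilon c_q$. Therefore $f(p_2)-\epsilon f(p_1)$ has no poles on the
normalization of~$\Gamma$ and is constant. It follows that $\Gamma$ is the graph
of an automorphism of~$C$.

Thus the automorphisms of $C$ that preserve $dx$ and take $f$ to
$\pm f+\const$ act transitively on the zeros of~$dx$. They act freely, since the
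local involutions are not algebraic. So they form a finite group, which acts
faithfully by maps $f\mapsto\pm f+\const$. Its order is $1$ or~$2$.

If the order is $1$, then $f$ has a single simple pole and $C$ is rational. The
form $dx$ has one zero and poles of total order~$3$. A triple pole would give
$f=1/\zeta+\const$, which is excluded. So there is a coordinate $w$ such that
$w=1$ is the zero and $w=0,\infty$ are poles.

If the order is $2$, then the fixed points of the involution are poles of~$dx$.
On the quotient curve $dx$ has exactly one zero, which is simple. This is
impossible in positive genus, since a form cannot have a single simple pole.
So the quotient is rational and has at most three poles. The double covering
therefore has exactly two branch points. We place them at $w=0,\infty$ and the
zero at $w=1$.

In both cases, after adding a constant to~$f$, we have
\begin{equation}\label{w}
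Dw=\frac{w(a+bw)}{1-w},\qquad w=1+\kappa\zeta+\dots,\qquad
f=\frac{\kappa w^\nu}{w-1},
\end{equation}
where $\kappa^2=-a-b\ne0$. Here $\nu=0$ in the first case and $\nu=1/2$ in the
second.

\begin{lemma}\label{beta}
For any $a,b$ with $a+b\ne0$, the series $K=f-\sigma f$ defined by~{\rm(\ref{w})}
corresponds to the class~{\rm(A)} if $\nu=0$, and to the class~{\rm(B)} if
$\nu=1/2$, with $c=-ab/(a+b)$.
\end{lemma}

{\bf Proof.} All coefficients are rational in $a,b$, so we may assume $a,b<0$.
Put $\xi=-1/(a\psi)$ and $\eta=-1/(b\psi)$. Then
$e^{-x/\psi}=w^\xi\bigl((a+bw)/(a+b)\bigr)^{-\xi-\eta}$. By Laplace's method,
(\ref{Lap}) is the asymptotic expansion as $\psi\to+0$ of the beta integral
$$
\int_{w=0}^{w=\infty}e^{-x/\psi}f\,dx=\const\cdot\const^{1/\psi}\,
\frac{\Gamma(\xi+\nu)\Gamma(\eta+1-\nu)}{\Gamma(\xi+\eta+1)}.
$$
Stirling's formula and the duplication formula give
$$
R=\frac{S(\xi)S(\eta)}{S(\xi+\eta)}\quad(\nu=0),\qquad
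R=\frac{S(2\xi)S(2\eta)}{S(\xi)S(\eta)S(\xi+\eta)}\quad(\nu=1/2),
$$
as required.\qed

\subsection{Transcendence degree one}\label{s:one}

Let $n=1$. A {\it root} is an element $\alpha=\iota K$, where $\iota$ is a branch
with values in~$\oL$. The root determines the branch, so we have a symmetric
rational pairing $\langle\alpha,\beta\rangle$ of roots. It is $1/h$ times the
order of $B$ along the algebraic curve with generic point $(\alpha,\beta)$.
Hence each root has a nonzero pairing with only finitely many roots. The group
$\cG$ of automorphisms of $\oL$ over $\C$ commuting with $D$ acts transitively
on the roots and preserves the pairing.

By Lemma~\ref{loc}, $\langle K,K\rangle=2$, and $\sigma\in\cG$ acts by
$\sigma\alpha=\alpha-\langle\alpha,K\rangle K$. Conjugating $\sigma$, we see that
for every root $\beta$ the reflection
$\alpha\mapsto\alpha-\langle\alpha,\beta\rangle\beta$ is induced by an element
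of~$\cG$. In particular, the pairing extends to a bilinear form on the complex
span of the roots.

Join two roots by an edge if their pairing is nonzero, and let $\Delta$ be the
connected component of~$K$. If $\alpha_0,\alpha_1,\alpha_2,\alpha_3$ were a
shortest path, the root $\alpha_1-\langle\alpha_1,\alpha_2\rangle\alpha_2$ would
be joined to both $\alpha_0$ and~$\alpha_3$. So $\Delta$ has diameter at most
two, and is finite.

Let $C$ be the curve whose function field $L_0$ is generated by the symmetric
functions of $\Delta$ and their derivatives. Since $\sigma\Delta=\Delta$, we have
$L_0\subset\C((x))$. This inclusion defines a point $p_0\in C$ at which $dx$ is
regular and nonzero. Any point $p$ at which $dx$ is regular defines an
embedding $L_0\to\cP$, which extends to $\iota:\oL\to\cP$. Suppose that
$\iota\alpha\notin\C[[x]]$ for some $\alpha\in\Delta$. By Lemma~\ref{loc}, the
branch taking $K$ to $\iota\alpha$ has a nonzero pairing with~$\id$. Hence
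$\iota\oL=\oL$ and $\iota\alpha\in\Delta$. Then $\iota\Delta=\Delta$, so $\iota$ is
the identity on $L_0$, and $p=p_0$.

We conclude that $dx$ has no zeros on~$C$. The function $K$ is algebraic
on~$C$, bounded near the poles of~$dx$, and holomorphic and unramified at all
other points except~$p_0$. Let $\cV$ be the span of its analytic continuations,
$r=\dim\cV$, and let $G$ be the finite monodromy group. The monodromy at $p_0$
is the reflection~$\sigma$.

The curve $C$ is not elliptic, for then $\sigma$ would be a commutator, whereas
$\det\sigma=-1$. If $dx$ has one double pole, then $\zeta K$ is an entire
function of~$x$ and $K$ is bounded at infinity. So $K=2/\zeta$ and $\Omega=1$.

There remains the case where $C$ is rational with the coordinate $w=e^{ux}$,
$u\ne0$. The group $G$ is generated by $\sigma$ and the monodromy $M$ at $w=0$.
It is irreducible, since an irreducible summand on which $\sigma$ is nontrivial
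contains~$K$. The pairing on $\cV$ is therefore nondegenerate. As it is
rational on the roots, $G$ consists of rational matrices in a basis of roots.

The operators $M$ and $\sigma M$ have no common eigenvalue. Indeed, let
$\sigma Mv=\epsilon v$, $v\ne0$. Then $(M-\epsilon)v$ is a multiple of~$K$, and it
is nonzero by irreducibility. So the image of $M-\epsilon$ is $G$-invariant and
equals~$\cV$.

Write the eigenvalues of the monodromy at $0$ and $\infty$ as
$e^{2\pi i\mu_j}$ and $e^{2\pi i\nu_j}$, with $\mu_j,\nu_j\in[0,1)$. By
rationality, the nonzero elements of each of these two collections are
symmetric about~$1/2$. The space $\cV$ is spanned by the vectors $M^jK$, and
also by the vectors $(\sigma M)^jK$. So the eigenvalues of the finite order
operators $M$ and $\sigma M$ are simple, and at most one of the $2r$ numbers
is zero. Thus
\begin{equation}\label{Fuchs}
\sum\mu_j+\sum\nu_j\ge r-\tfrac12 .
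\end{equation}

Consider the Wronskian of a basis of $\cV$ with respect to
$\vartheta=w\,d/dw$. A power of it is rational in~$w$, so the sum of its orders
is zero. Its order is at least $\sum\mu_j$ at~$0$, at least $\sum\nu_j$
at~$\infty$, at least $\frac12-r$ at~$1$, and nonnegative elsewhere. So all
these inequalities, including~(\ref{Fuchs}), are equalities. By Cramer's rule,
the monic operator of order $r$ in $\vartheta$ annihilating $\cV$ has rational
coefficients whose only possible pole is a simple one at $w=1$. Its exponents
at $0$ and $\infty$ are $\mu_j$ and~$\nu_j$. Hence $\cV$ is the solution space of
the hypergeometric equation
\begin{equation}\label{hyp}
\Bigl(\prod_{j=1}^r(\vartheta-\mu_j)-w\prod_{j=1}^r(\vartheta+\nu_j)\Bigr)K=0 .
\end{equation}

Exactly one exponent vanishes. Changing the sign of $u$ if necessary, we may
assume that it is one of the~$\nu_j$. Both characteristic polynomials are
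products of cyclotomic ones, so
\begin{equation}\label{cyc}
\prod_{j=1}^r\frac{T-e^{2\pi i\mu_j}}{T-e^{2\pi i\nu_j}}
=\frac{(T^{m_1}-1)\dots(T^{m_k}-1)}{(T^{l_1}-1)\dots(T^{l_{k+1}}-1)},
\qquad \sum m_i=\sum l_j,
\end{equation}
with $m_i\ne l_j$. Conversely, any such collection $(m;l)$ defines
$\mu_j,\nu_j$, by writing~(\ref{cyc}) in lowest terms. We use the following
known facts~\cite{BH,RV}, \cite[Secs.~3,~4]{Bo}.

{\it The monodromy group of the resulting equation~{\rm(\ref{hyp})} is
irreducible and defined over~$\Q$, and the monodromy at $w=1$ is a reflection.
The group is finite if and only if~{\rm(\ref{ratio})} holds.}

\begin{lemma}\label{gamma}
The series $K$ satisfies~{\rm(\ref{hyp})}, {\rm(\ref{cyc})} with $w=e^{ux}$ if and
only if $\Omega=\prod\Lambda(u/m_i)\prod\Lambda(-u/l_j)$.
\end{lemma}

{\bf Proof.} Put $\xi=1/(u\psi)$. The formal Laplace transform~(\ref{Lap})
takes $\vartheta$ to $\xi$, and $w$ to the shift $\xi\mapsto\xi-1$. So it takes
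(\ref{hyp}) to a first order difference equation. Up to a factor, the only
solution of this equation in $\xi^{-1/2}\C[[\xi^{-1}]]$ is the asymptotic
expansion of
$$
\prod_{j=1}^r\frac{\Gamma(\xi+\nu_j)}{\Gamma(\xi+1-\mu_j)}
=\const\cdot\const^\xi\,\frac{\prod\Gamma(l_j\xi)}{\prod\Gamma(m_i\xi)}.
$$
The equality follows from the symmetry of the $\mu_j$ and Gauss's
multiplication formula. Thus $R=\prod S(l_j\xi)/\prod S(m_i\xi)$.\qed

A common factor of $(m;l)$ can be absorbed in~$u$. The first series
in~(\ref{series}) gives classes~(A), and the other two give classes~(B). This
proves the ``only if'' part of Theorem~\ref{main}.

\subsection{The KP and BKP hierarchies}\label{s:KP}

We turn to the construction of the equations. Define $w$ and $f$
by~(\ref{w}). A bar denotes the action of~$\sigma$, and a subscript $i$ on
$w,z,f$ denotes evaluation at~$\zeta_i$.

Let $\Omega$ be a class~(B) with $a+b\ne0$, so that $\nu=1/2$ by
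Lemma~\ref{beta}. The series $z=w^{1/2}=1+\dots$ satisfies
$$
(2D+b)z=\kappa f,\qquad
(2D-ka)\frac{z^k}k=\bigl(2D+(k+2)b\bigr)\frac{z^{k+2}}{k+2}.
$$
Take the odd parts, and recall that $D$ corresponds to division by~$\psi$. We
get $\omega_{\phi_k}=(z^k-\bar z^k)/k$ for the insertions $\phi_k$ of
Theorem~\ref{BKP}. The first equation also gives
$$
\delta\log\frac{z_1-z_2}{z_1+z_2}
=\kappa\,\frac{z_2f_1-z_1f_2}{z_1^2-z_2^2}=-f_1f_2 .
$$
Since the properties~(\ref{A}) characterize $A$, it follows that
$$
A=\frac{(z_1-z_2)(z_1+\bar z_2)(\bar z_1+z_2)(\bar z_1-\bar z_2)}
{(z_1+z_2)(z_1-\bar z_2)(\bar z_1-z_2)(\bar z_1+\bar z_2)} .
$$
These are exactly the frequencies and the interaction factors of the
$N$-soliton $\tau$-function of the BKP hierarchy~\cite{DJKM,JM} with the
parameters $(z_i,-\bar z_i)$. Each Hirota equation of the hierarchy is an
autonomous equation for the logarithm of a $\tau$-function. By
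Lemma~\ref{sol} it holds for~$F$. Theorem~\ref{BKP} is proved.

For a class~(A) with $a+b\ne0$ we have
$\delta\log(w_1-w_2)=-b-f_1f_2$. In the same way,
$$
A=\frac{(w_1-w_2)(\bar w_1-\bar w_2)}{(w_1-\bar w_2)(\bar w_1-w_2)},
$$
and $(w^k-\bar w^k)/k=\omega_\phi$ for
\begin{equation}\label{KPins}
\phi=\kappa\,\frac{(1-a\psi)(1-2a\psi)\dots(1-(k-1)a\psi)}
{(1+b\psi)(1+2b\psi)\dots(1+kb\psi)}.
\end{equation}
So $\tau_N$ is the $N$-soliton $\tau$-function of the KP hierarchy, and we
recover the KP integrability established in~\cite{Ka,A,Kr}.

In both cases the first equation of the hierarchy is nontrivial, since its
term of highest order is a power of $\p_\phi$ with $\phi\ne0$. If $a+b=0$ in (A)
or~(B), then $a=b=0$ and $\Omega=\Lambda(c)$. This class is covered by permuting
the parameters in~(A), or by~(\ref{KdV}) if $c=0$.

\subsection{Bilinear equations for factorial ratios}

Let $\Omega$ correspond to an integral factorial ratio, as in~(C). By
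Lemma~\ref{gamma}, $K$ solves~(\ref{hyp}), whose monodromy group $G$ is finite.
So $K$ is an algebraic function of~$w$. We write $\gamma$ for $K$ regarded as a
vector of the solution space~$\cV$, and now call the elements of the orbit
$G\gamma$ roots. The vector $\gamma$ spans the $(-1)$-eigenspace of~$\sigma$, so
the roots span a rational form of~$\cV$. Choose a $G$-invariant positive
definite rational scalar product on it with $(\gamma,\gamma)=2$. The product of
two roots is rational and is twice the cosine of a rational multiple of~$\pi$.
So it is an integer. The root lattice $Q$ is spanned by the vectors
$M^j\gamma$. The operator $1-M$ is invertible, since no $\mu_j$ is zero.

Let $Y$ be the compact Riemann surface of~$K$, and let $p_0\in Y$ be the point
over $w=1$ with the local coordinate~$\zeta$. Locally over $w\ne0,1,\infty$ the
sheets of $Y$ are labelled by the roots. So we may speak of the point $-p$, and
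of the product $(p,q)$ of two points in the same fibre.

\begin{lemma}\label{ext}
The function $A$ extends to a symmetric rational function on $Y\times Y$. Its
divisor is supported on $w(p)=w(q)$ and has the multiplicities $(p,q)$. For
general $q$ we have $A(p,q)=\exp(p,\Phi_q)$, where $\Phi_q$ is a multivalued
$\cV$-valued function of $w=w(p)$ with a branch vanishing at $w=0$.
\end{lemma}

{\bf Proof.} Fix a general $q$, labelled by a root~$\beta$. On the Galois closure
of $Y$ over the $w$-line, take a $G$-equivariant $\cV$-valued $1$-form whose only
poles are simple poles over $w(q)$, with residues $g\beta$, $g\in G$. It exists
by averaging, since $\sum g\beta=0$. Let $\Phi_q$ be its integral from $w=0$.

Continuation along loops in the $w$-line acts on $\Phi_q$ by affine maps with
linear parts in~$G$. We claim that their translation parts lie in $2\pi iQ$. The
loop around $0$ acts linearly, say by~$M$. The loop around $w(q)$ is the
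translation by $2\pi i$ times a root. The loops around $1$ and $\infty$ have
fixed points, because the form is regular there. So the loop around $1$ acts
by $\Phi\mapsto\sigma\Phi+t\gamma$ with $t\in\C$, and some map
$$
\Phi\mapsto\sigma M\Phi+t\gamma+2\pi i\rho,\qquad\rho\in Q,
$$
has a fixed point. Hence $t\gamma+2\pi i\rho$ is orthogonal to the vectors fixed
by~$\sigma M$. Take $v=(1-M)^{-1}\gamma$. From $(\gamma,\gamma)=2$ we get
$(v,\gamma)=1$, and then $\sigma Mv=v$. Moreover $M^{-j}v-v\in Q$, so
$(v,M^j\gamma)\in\Z$ for all~$j$. Therefore $t=-2\pi i(\rho,v)\in2\pi i\Z$, as
claimed.

Thus $A'(p,q)=\exp(p,\Phi_q)$ is a rational function of $p\in Y$. It is the
unique function with the stated divisor that equals $1$ over $w=0$. By the
seesaw principle it is rational in $(p,q)$. It is inverted by each of the
maps $p\mapsto-p$ and $q\mapsto-q$. The divisor of $A'(p,q)/A'(q,p)$ consists of
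fibres of the two projections, so this ratio is a product $\chi(p)\chi'(q)$.
The inversion property makes both factors constant, and on the diagonal the
ratio is~$1$. So $A'$ is symmetric, and its divisor contains no fibres.

It remains to check~(\ref{A}) for~$A'$. For fixed $q$, each of the functions
$\delta\log A'$ and $K$ of the point $p$ has the form $(p,\Psi(w))$, with $\Psi$
algebraic and equivariant. In both cases $\Psi$ is bounded except for a simple
pole in $\zeta$ at $w=1$, whose residue is a multiple of~$\gamma$. A bounded
equivariant function is an invariant constant, hence zero. So $\delta\log A'$
is proportional to $K(p)$, and by symmetry it is a constant times $K(p)K(q)$.
The divisor of $A'$ at $(p_0,p_0)$ shows that the constant is~$-1$. Finally,
$-p_0=p_0$ gives $A'(p,p_0)=\pm1$, and the value over $w(p)=0$ is~$1$.\qed

Put
$$
c(p)=\lim_{q\to p}\frac{A(p,q)}{(x(p)-x(q))^2}.
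$$
For a $\cV$-valued function $\Phi(w)$ set
\begin{equation}\label{Hir}
H[\Phi](w)=\sum_{w(p)=w}c(p)\bigl(e^{(p,\Phi)}-1\bigr)-\frac12(D\Phi,D\Phi).
\end{equation}
Since $c(-p)=c(p)$, this expression is even in~$\Phi$.

\begin{lemma}\label{res}
For general $q_1,\dots,q_N\in Y$,
$$
\sum_{\epsilon\in\{\pm1\}^N}\ \prod_{i<j,\ \epsilon_i=\epsilon_j}A(q_i,q_j)\cdot
H\Bigl[\sum_i\epsilon_i\Phi_{q_i}\Bigr]=0 .
$$
\end{lemma}

{\bf Proof.} The sum is a rational function of~$w$. We show that it has no
poles and vanishes at~$0$. Only the points $0,\infty,1,w(q_i)$ need to be
examined.

Let $p$ lie over $0$ or $\infty$, with a local coordinate $s$, $s^e=w^{\pm1}$.
Let $\alpha$ be a sheet through~$p$, and $g$ the local monodromy. Near $(p,p)$
the function $A$ is a unit times a homogeneous function of $s_1,s_2$ of degree
$\sum_{j=0}^{e-1}(\alpha,g^j\alpha)\ge0$. Hence $c$ is bounded. So each term is
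bounded at $\infty$ and vanishes at~$0$.

Near $w=1$, the divisor of $A$ shows that $c=O(\zeta^{-1})$ on the sheets other
than $\pm\gamma$. On these two sheets $c=(16x^2)^{-1}(1+O(x))$, and modulo
$2\pi i$ we have $(\gamma,\Phi)=\ell\zeta+O(\zeta^3)$ for some~$\ell$. Their joint
contribution to~(\ref{Hir}) is $\ell^2/(8x)+O(1)$. On the other hand,
$D\Phi=\ell\gamma/(2\zeta)+O(1)$, so
$\frac12(D\Phi,D\Phi)=\ell^2/(8x)+O(\zeta^{-1})$. Thus $H[\Phi]=O(x^{-1/2})$.
Being single-valued, it is regular.

Near $w(q_1)$ use the coordinate $y=x-x(q_1)$, and let $\beta$ be the sheet
through~$q_1$. Fix $\epsilon_2,\dots,\epsilon_N$, and put
$E(p)=\prod_{i\ge2}A(p,q_i)^{\epsilon_i}$ and $E_1=E(q_1)$. The terms with
$\epsilon_1=1$ and $\epsilon_1=-1$ have weights in the ratio $E_1:1$. Up to a
common factor, their exponential parts add up to
\begin{equation}\label{sum}
\sum_\alpha c(\alpha)E(\alpha)\bigl(E_1A(\alpha,q_1)+A(\alpha,q_1)^{-1}\bigr).
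\end{equation}

Let $(\alpha,\beta)=-1$ and $A(\alpha,q_1)\sim\rho/y$. Then $\alpha+\beta$ is a
root. Since $A$ is symmetric and multiplicative in the roots, we have
$A(\alpha+\beta,q_1)\sim\rho\,c(\beta)\,y$, and at $y=0$
$$
E(\alpha+\beta)=E(\alpha)E_1,\qquad c(\alpha+\beta)=-\rho^2c(\alpha)c(\beta).
$$
So the simple poles of the terms $\alpha$ and $\alpha+\beta$ in~(\ref{sum})
cancel.

The only other poles come from $\alpha=\pm\beta$. Write
$$
A(\beta,q_1)=c(q_1)y^2(1+\ell y+\dots),\qquad E(\beta)=E_1(1+jy+\dots).
$$
The symmetry of $A$ gives $c(\beta)=c(q_1)(1+2\ell y+\dots)$. So the principal
part of~(\ref{sum}) is
$$
(E_1+1)(y^{-2}+\ell y^{-1})+(E_1-1)jy^{-1}.
$$
For $\epsilon_1=\pm1$ the principal part of $\frac12(D\Phi,D\Phi)$ is
$y^{-2}+(\ell\pm j)y^{-1}$. With the weights $E_1$ and $1$, these cancel the
expression above.\qed

Expand $\Phi_q$ in positive fractional powers of~$w$. For $q$ near $p_0$, each
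coordinate of each coefficient is an odd power series in $\zeta(q)$. So it
equals $\omega_\phi$ for some insertion~$\phi$. Replace it by~$\p_\phi$, and
substitute the resulting series into~(\ref{Hir}). The coefficient $H_k$ of each
power $w^k$ is an even polynomial in finitely many~$\p_\phi$.

Consider the Hirota equations
$$
H_k(\p^{(1)}-\p^{(2)})\,\tau\otimes\tau\big|_{\rm diag}=0 .
$$
For $\tau=\tau_N$, the coefficient of a monomial in the $y_i$ on the left is
proportional to the coefficient of $w^k$ in the sum of Lemma~\ref{res}, formed
from those indices $i$ for which $y_i$ enters linearly. So $\tau_N$ satisfies
these equations. By Lemma~\ref{sol}, so does~$e^F$.

Not all the $H_k$ vanish as elements of the symmetric algebra of the space of
insertions. Otherwise $H[2\Phi_q]$ would be zero, whereas it has a pole of
order four at $w(q)$. Theorem~\ref{main} is proved.

\section{Odds and ends}

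\subsection{Equations in the original variables}

We prove Theorem~\ref{orig}. For $b=c=0$ the insertions in Theorem~\ref{BKP}
and in~(\ref{KPins}) are polynomials in~$\psi$. This gives the ``if'' part. For
example, for $\Omega=\Lambda(a)$ the first KP equation reads
$$
\p_0\p_1F-\frac12(\p_0^2F)^2-\frac1{12}\p_0^4F=a\,(2\,\p_0\p_2F-\p_1^2F).
$$
This is a form of the equation from which~(\ref{KdV}) is derived in~\cite{KL}.

Conversely, let $F$ satisfy an equation with the insertions
$1,\psi,\dots,\psi^m$. Then the series $K^{(-1)},\dots,K^{(-m-1)}$ are
algebraically dependent. Otherwise the last paragraph of the proof of
Theorem~\ref{alg} would apply to $\tau_N$ itself. We claim that either $x$ or
$K^{(-1)}$ lies in~$L$.

Suppose $x\notin L$. Then $x$ is transcendental over~$L$, as one sees by taking
the trace. The primitives of $K,xK,\dots,x^mK$ are algebraically dependent
over $L(x)$. By Ostrowski's theorem~\cite{O}, algebraically dependent
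primitives have a nontrivial linear combination, with constant coefficients,
in the ground field. So $p(x)K$ has a primitive in $L(x)$ for some polynomial
$p\ne0$. The derivation $\p/\p x$ of $L(x)$ over $L$ commutes with~$D$. Applying
it $\deg p$ times, we get $K^{(-1)}\in L(x)$. Applying it once more, we get
$K^{(-1)}\in L+\C x$. As $K^{(-1)}$ is odd in~$\zeta$, it lies in~$L$.

If $n=1$ and $\Omega\ne1$, both possibilities are excluded. The function
$x=u^{-1}\log w$ is not algebraic. Neither is $K^{(-1)}$, because some branch of
$K$ has a nonzero limit at $w=\infty$.

If $n=2$ and $ab\ne0$, consider the points $p,\bar p\in C$ over $w=0$ and
$w=-a/b$. The vector field $D$ has simple zeros there, so in suitable local
coordinates on $C\times C$ it is a linear combination of $s\,\p/\p s$ and
$\bar s\,\p/\p\bar s$. The derivative of an element of $\C((s))((\bar s))$
therefore has no constant term. Since $f(p)\ne f(\bar p)$, neither $1$ nor $K$
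has a primitive in~$L$.

There remain $\Omega=1$ and the case $ab=0$ of~(\ref{w}). These give the classes
of Theorem~\ref{orig}.

\subsection{Difference equations and $\kappa$-classes}

Some Hodge integrals are governed by differential-difference equations, such
as the intermediate long wave and the fractional Volterra
equations~\cite{Bu,LYZZ}. Allowing shifts does not enlarge the list:

{\it if $\Omega$ is not one of the classes {\rm(A), (B), (C)}, then for any
distinct insertions $\chi_1,\dots,\chi_s$ the functions $F(t+\chi_j)$ and their
derivatives along linearly independent insertions are algebraically
independent over $\C((\hbar))(t_0,t_1,\dots)$.}

Here are the changes needed in the proof. We may assume that the $\chi_j$ lie
in the span of $\phi_1,\dots,\phi_r$ and, after a common shift, that
$\sum\chi_j=0$. The count in Lemma~\ref{sol}, now for $s$ functions, again gives
a relation among derivatives of order at least two. Multiply it by a power of
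$\prod Z(t+\chi_j)$. Then $Q$ is a power series in the differences, and the
proof of the lemma goes through. The shift by $\chi$ multiplies $y_i$ by
$\exp\omega_\chi(\zeta_i)\in\cK_N$. So in the proof of Theorem~\ref{alg} the
monomials $\eta^{\bf k}$ are multiplied by exponentials of $s$ distinct linear
forms in~$\eta$. These products are still linearly independent, since a
substitution of power series with nonzero Jacobian is injective.

One may also multiply $\Omega$ by $\exp\sum r_j\kappa_j$ with arbitrary
$r_j\in\C$. This changes only the constants by which $t_2,t_3,\dots$ are shifted
in~(\ref{Giv}), and their values were never used. So the list and the
autonomous equations are the same for all~$r_j$.

\subsection{An example and two questions}

Let us check~(\ref{BKP1}) at $t=0$ in order $\hbar^2$. Only $\ocM_{0;4}$ and
$\ocM_{1;2}$ contribute. On the first space $\psi_i$ has degree~$1$. On the
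second, each of $\psi_i\psi_j$ and $\lambda_1\psi_i$ has degree $1/24$, and the
class~(B) equals $1+(c-\frac{a+b}2)\lambda_1$. The coefficients of $\hbar^2$ are
$$
F_{1113}=-\frac{(a+b)^2(a+7b)}{32},\qquad
F_{33}-F_{15}=\frac{(a+b)^2(a+7b)}{96},
$$
in agreement with the equation.

For the sporadic classes we have not determined the least order of an
equation. For Chebyshev's ratio the monodromy group is the Weyl group
of~$E_8$~\cite{Bo}, and one may ask whether the equations $H_k$ belong to a
Kac--Wakimoto hierarchy of this type. Hodge classes are cohomological field
theories of rank one. The corresponding classification for semisimple theories
of higher rank is not addressed here.

\end{document}
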